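\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}

\newcommand{\dd}{\,\mathrm d}
\newcommand{\R}{\mathbb R}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\phi}{\varphi}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cN}{\mathcal N}
\newcommand{\sS}{\mathsf S}
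\newcommand{\sE}{\mathsf E}
\newcommand{\sB}{\mathsf B}
\newcommand{\bA}{\mathbb A}
\newcommand{\bB}{\mathbb B}
\newcommand{\bJ}{\mathbb J}
\newcommand{\bL}{\mathbb L}

\title[The monokinetic Vlasov--Maxwell system as a mean-field limit]{Derivation of the monokinetic Vlasov--Maxwell system from charges as small as the classical electron radius}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We derive the equations of a cold relativistic plasma from the dynamics of $N$ rigid charges of radius $r_N$ coupled to the Maxwell field in three dimensions. Earlier mean-field results for this model require $r_N\geq N^{-\gamma}$ with $\gamma<1/12$. In the monokinetic regime we treat all radii $r_N\to0$ that are compatible with a bounded energy, that is $r_N\gtrsim 1/N$. If $Nr_N\to\infty$ the limit is the monokinetic Vlasov--Maxwell system. If $r_N$ is of order $1/N$, the order of the classical electron radius, the limit is different and contains Abraham's electromagnetic mass.

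We first construct local strong solutions of the limit system. We then prove convergence, with a rate and for as long as the limit is regular. The proof uses a joint modulated energy for the particles and the field, resembling the one in M\'enard's work on sprays, together with a corrector that accounts for the self-force.
\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the mean-field limit of a large number of classical charges that interact through the electromagnetic field they generate. The Maxwell--Lorentz equations have no meaning for point charges, so we use the standard model of Abraham \cite{Abraham,Spohn}, in which each charge is a small rigid ball. Fix a radial function $\phi\in\mathcal C_c^\infty(B(0,1))$ on $\R^3$ with $\phi\geq0$ and $\int\phi=1$, and set $\phi_r:=r^{-3}\phi(\cdot/r)$. For $N$ particles of radius $r=r_N$, with charge and bare mass equal to $1/N$, the positions $q_i$, the momenta $p_i$ and the field $F_N=(E_N,B_N)$ satisfy
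\begin{equation}\label{micro}
\left\{
\begin{aligned}
&\dot q_i=\frac{p_i}{\sqrt{1+|p_i|^2}},\qquad
\dot p_i=(\phi_r\ast E_N)(q_i)+\dot q_i\times(\phi_r\ast B_N)(q_i),\\
&\partial_tE_N=\curl B_N-j_N,\qquad \partial_tB_N=-\curl E_N,\\
&\div E_N=\rho_N-n,\qquad \div B_N=0,\\
&\rho_N=\frac1N\sum_{i=1}^N\phi_r(\cdot-q_i),\qquad j_N=\frac1N\sum_{i=1}^N\dot q_i\,\phi_r(\cdot-q_i).
\end{aligned}\right.
\end{equation}
Here $n\in\mathcal C_c^\infty(\R^3)$ is a fixed background charge, which may be zero. Retardation, radiation and the action of each charge on itself are all present in \eqref{micro}.

When $N\to\infty$ and $r_N\to0$, the expected limit is the relativistic Vlasov--Maxwell system, in which Maxwell's equations are coupled to
\begin{equation}\label{VM}
\partial_tf+\hat p\cdot\nabla_xf+(E+\hat p\times B)\cdot\nabla_pf=0,\qquad \hat p:=\frac p{\sqrt{1+|p|^2}}.
\end{equation}
The radius cannot be arbitrarily small. Set
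\begin{equation*}
\lambda_N:=\frac1{Nr_N},\qquad e_0:=\frac12\iint\frac{\phi(x)\phi(y)}{4\pi|x-y|}\dd x\dd y.
\end{equation*}
Since $\phi\geq0$, Gauss's law gives $\norm{E_N}_{L^2}\geq(2e_0\lambda_N)^{1/2}-\norm{n}_{\dot H^{-1}}$. A bounded energy therefore forces $r_N\gtrsim1/N$. The length $1/N$ is the classical electron radius in our units: at this scale the field attached to a particle has an energy comparable to its rest mass.

We identify the limit in this whole range for monokinetic (or cold) data. If $\lambda_N\to\lambda\in[0,\infty)$, it is
\begin{equation}\label{macro}
\left\{
\begin{aligned}
&\partial_t\rho+\div(\rho v)=0,\\
&(\partial_t+v\cdot\nabla)P_\lambda(v)=E+v\times B,\\
&\partial_tE=\curl B-\rho v,\qquad\partial_tB=-\curl E,\\
&\div E=\rho-n,\qquad\div B=0,
\end{aligned}\right.
\end{equation}
where, for $|u|<1$,
\begin{equation}\label{defP}
P_\lambda(u):=\frac u{\sqrt{1-|u|^2}}-\lambda\nabla W(u),\qquad
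W(u):=e_0(1-|u|^2)\frac{\operatorname{artanh}|u|}{|u|}.
\end{equation}
For $\lambda=0$ this is the relativistic pressureless Euler--Maxwell system, and $f=\rho\otimes\delta_{p=P_0(v)}$ solves \eqref{VM}. For $\lambda>0$ the additional term is Abraham's electromagnetic momentum, and $P_\lambda(u)=(1+\frac43\lambda e_0)u+O(|u|^3)$.

The classical theory of mean-field limits, due to Braun and Hepp \cite{BraunHepp} and Dobrushin \cite{Dobrushin}, concerns smooth instantaneous forces. For particles coupled to a hyperbolic field the following results are known.

In \cite{EKR}, Elskens, Kiessling and Ricci treated particles coupled to a scalar wave equation, and in \cite{Golse} Golse treated the Maxwell field. In both works the radius is fixed, and the limit is a regularized equation.

In \cite{Lazarovici}, Lazarovici obtained the Vlasov--Maxwell system itself from \eqref{micro}, for typical data and radii $r_N\geq N^{-\gamma}$ with $\gamma<1/12$. To our knowledge this is the smallest radius reached in the literature. It is far larger than the distance $N^{-1/3}$ between neighbours, so that each charge overlaps with a diverging number of others.

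The electromagnetic mass was justified by Kunze and Spohn for one charge in a slowly varying external field \cite{KS1}, and for a fixed number of slow and distant charges \cite{KS2}.

More is known when the field is replaced by the instantaneous Coulomb force. For general velocity distributions, Duerinckx and Jabin \cite{DJ} recently derived the Vlasov--Poisson equation in dimension two. In dimension three the problem is open: see \cite{FP} for a cutoff of size $N^{-5/12+\varepsilon}$, and \cite{NN} for less singular forces with a microscopic noise.

For monokinetic data, Duerinckx and Serfaty treated Coulomb point charges in the appendix of \cite{Serfaty}, by means of a modulated energy. Ben Porat \cite{BenPorat} extended their result to a relativistic kinetic energy, the interaction still being electrostatic.

In \cite{Menard}, M\'enard carried this method over to particles coupled to a continuous unknown with its own dynamics, namely the vorticity of a planar fluid. He uses a single functional for the whole system. It contains the $L^2$ distance between the continuous unknowns, and this term absorbs the cross terms between the fluid and the particles. Our functional has a similar form, with the radiation field in the place of the vorticity.

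Surveys of the modulated energy method and of the dynamics of classical charges can be found in \cite{Rosenzweig} and \cite{Spohn} respectively.

\subsection{Main results}

For $F=(E,B)\in\R^6$ and $|u|<1$ we write
\begin{equation*}
Q_u(F):=\frac12|F|^2-u\cdot(E\times B),\qquad\text{so that}\qquad \frac{1-|u|}2|F|^2\leq Q_u(F)\leq|F|^2.
\end{equation*}
We work with the following notions of solution.

\begin{definition}\label{def_macro}
A regular solution of \eqref{macro} on $[0,T]$ is a solution $(\rho,v,F)$, with $F=(E,B)$, such that
\begin{enumerate}
\item $\rho\in L^\infty([0,T]\times\R^3)$ and each $\rho(t)$ is a probability density;
\item $v$ is of class $\mathcal C^2$ on $[0,T]\times\R^3$, with bounded derivatives and $\sup|v|<1$;
\item $F\in\mathcal C([0,T],L^2)\cap W^{1,\infty}([0,T]\times\R^3)$.
\end{enumerate}
\end{definition}

\begin{definition}\label{def_micro}
A finite energy solution of \eqref{micro} consists of $\mathcal C^1$ curves $(q_i,p_i)$ and of a field $F_N\in\mathcal C([0,T],L^2)$ that satisfy \eqref{micro}, Maxwell's equations being understood in the sense of distributions.
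\end{definition}

\begin{remark}
Regular solutions are constructed in Theorem \ref{thm_lwp}. Any initial state with $F_N(0)\in L^2$ that satisfies the two divergence constraints generates a unique global finite energy solution. Indeed \eqref{micro} is a locally Lipschitz perturbation of the Maxwell group, and it conserves the energy. See \cite{BDD,Spohn}.
\end{remark}

A charge distribution $\phi$ moving with constant velocity $u$ carries the field $\sS_u=(\sE_u,\sB_u)$ given by
\begin{equation}\label{soliton}
\sE_u:=-\Gamma_u\nabla\psi_u,\qquad\sB_u:=u\times\sE_u,\qquad\Gamma_u:=\frac{I-u\otimes u}{1-|u|^2},
\end{equation}
where $\psi_u$ is the solution of $-\div(\Gamma_u\nabla\psi_u)=\phi$ that vanishes at infinity.

Let $(\rho,v,F)$ be the value at some time of a regular solution. Let $(F_N,q_i,p_i)$ be any state with $F_N\in L^2$ that satisfies the divergence constraints of \eqref{micro}. We set
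\begin{equation*}
\ell:=r_N+N^{-1/3},\qquad v_i:=v(q_i),\qquad
\cK:=\frac1N\sum_{i=1}^N\Big(\sqrt{1+|p_i|^2}-v_i\cdot p_i-\sqrt{1-|v_i|^2}\Big)\geq0,
\end{equation*}
and we define the modulated energy by
\begin{equation}\label{defH}
\cH:=\cK+\int_{\R^3}Q_{v(x)}(F_N-F)\dd x-\frac{\lambda_N}N\sum_{i=1}^NW(v_i)+C_0\ell^2.
\end{equation}
The third term removes the self-energy of the particles. It does not tend to zero when $\lambda>0$.

To describe what $\cH$ controls, fix $\chi\in\mathcal C_c^\infty(B(0,2),[0,1])$ equal to $1$ on $B(0,1)$ and let
\begin{gather*}
S_i(x):=\chi\Big(\frac{x-q_i}\ell\Big)\frac1{Nr^2}\,\sS_{v_i}\Big(\frac{x-q_i}r\Big),\qquad G:=F_N-F-\sum_{i=1}^NS_i,\\
\cI:=\frac1{N^2}\sum_{\substack{i\neq j\\|q_i-q_j|\leq4\ell}}\frac1{|q_i-q_j|+r},\qquad
\cN:=\cK+\norm G_{L^2}^2+\cI+\ell^2.
\end{gather*}
Thus $G$ is the part of the field error that is not attached to the particles, and $\cI$ is the interaction energy of close pairs.

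Throughout the paper we assume that
\begin{equation}\label{radius}
r_N\to0\qquad\text{and}\qquad\lambda_N\to\lambda\in[0,\infty),
\end{equation}
and that $N$ is large enough to have $\ell\leq1$. The constants $c$, $C$, $C_0$ and those implied by $O(\cdot)$ depend only on $\phi$, $\chi$, $T$, $\sup_N\lambda_N$ and the bounds in Definition \ref{def_macro}.

\begin{proposition}\label{prop_coercive}
If $C_0$ is large enough, then $c\,\cN\leq\cH\leq C\cN$.
\end{proposition}

We fix such a $C_0$ and state the main theorem.

\begin{theorem}\label{thm_main}
Assume \eqref{radius}. Let $(\rho,v,F)$ be a regular solution of \eqref{macro} on $[0,T]$. There exist $C$ and $N_0$ such that, for $N\geq N_0$ and for every finite energy solution of \eqref{micro}, the value $\cH_N(t)$ of \eqref{defH} at time $t$ satisfies
\begin{equation}\label{main_estimate}
\sup_{0\leq t\leq T}\cH_N(t)\leq C\Big(\cH_N(0)+N^{-2/3}+r_N^2+|\lambda_N-\lambda|^2\Big).
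\end{equation}
\end{theorem}

The statement is deterministic. It requires no lower bound on the distances between particles, no upper bound on their individual momenta, and no smallness of $T$ or $\lambda$. The next proposition turns it into a convergence result.

\begin{proposition}\label{prop_convergence}
We have $\norm{F_N-F}_{L^1+L^2}\leq C\cH^{1/2}$ and, for every $\zeta\in\mathcal C_c^1(\R^6)$,
\begin{equation}\label{conv_empirical}
\bigg|\frac1N\sum_{i=1}^N\zeta(q_i,p_i)-\int\zeta\big(x,P_0(v(x))\big)\rho(x)\dd x\bigg|\leq C_\zeta\,\cH^{1/2}.
\end{equation}
If $\cH\to0$ as $N\to\infty$, then $F_N\rightharpoonup F$ weakly in $L^2$ and
\begin{equation}\label{defect}
\norm{F_N-F}_{L^2}^2\longrightarrow\lambda\int\norm{\sS_{v(x)}}_{L^2}^2\,\rho(x)\dd x.
\end{equation}
\end{proposition}

Hence, if $\cH_N(0)\to0$, the particles and the field converge to the solution of \eqref{macro} on all of $[0,T]$. When $\lambda=0$ this hypothesis only says that initially $\cK\to0$ and $F_N\to F$ in $L^2$. For every $\lambda$, it is satisfied by independent particles that carry their own fields.

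\begin{proposition}\label{prop_data}
Let $(\rho_0,v_0,F_0)$ be the initial value of a regular solution. Let $q_1,\dots,q_N$ be independent with law $\rho_0$, and set $p_i:=P_0(v_0(q_i))$ and
\begin{gather*}
Y_i(x):=\frac1{Nr^2}\,\sS_{v_0(q_i)}\Big(\frac{x-q_i}r\Big),\\
F_N(0):=F_0+\sum_{i=1}^N(Y_i-\mathbb EY_i)+\big(\nabla\Delta^{-1}(\phi_r\ast\rho_0-\rho_0),0\big).
\end{gather*}
Then the divergence constraints hold and $\mathbb E\,\cH_N(0)\leq C(N^{-2/3}+r_N^2)$.
\end{proposition}

For instance, with these data and $r_N=1/(\lambda N)$, the error in \eqref{conv_empirical} is $O(N^{-1/3})$ in expectation, uniformly on $[0,T]$.

\begin{remark}
The condition $Nr_N\to\infty$ is sharp for the validity of \eqref{VM}. By \eqref{series} below, the matrix $P_\lambda'-P_0'$ is positive definite when $\lambda>0$. So if $\rho_0(E_0+v_0\times B_0)$ does not vanish identically, the solutions of \eqref{macro} with parameters $\lambda$ and $0$ have different initial accelerations on a set of positive charge.
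\end{remark}

\begin{remark}
We prove nothing about data with a spread of velocities, nor about times after the first singularity of \eqref{macro}. As recalled above, the first question is open in dimension three even for the Coulomb force.
\end{remark}

Let us comment on the proof. Modulated energies involving the Maxwell field have been used to compare continuous models by Brenier, Mauser and Puel \cite{BMP} and, in a relativistic form, by Salvi \cite{Salvi}. The use of the stress tensor, the removal of the self-energy and the control of close pairs are modelled on \cite{Serfaty}. The variational structure of the fields $\sS_u$ is known from their stability theory \cite{IKM,Spohn}.

When $\lambda=0$ these tools are enough for a qualitative result. When $\lambda>0$ they only give $\frac{\mathrm d}{\mathrm dt}\cH_N\lesssim\cH_N^{1/2}$, which is useless. The reason is that the self-fields produce terms that are linear in $G$ and in $\dot q_i-v_i$. The new step is to show that, for the momentum law \eqref{defP}, these terms are the time derivative of a small quantity up to admissible errors. This remains true when particles overlap.

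Section \ref{sec2} collects the properties of the fields $\sS_u$ and contains the Cauchy theory for \eqref{macro}. The four statements above are proved in Section \ref{sec3}, which only uses Subsection \ref{sub_soliton}.

\section{Local Well-Posedness}\label{sec2}

The aim of this section is the following result.

\begin{theorem}\label{thm_lwp}
Let $\lambda\geq0$ and let $s\geq4$ be an integer. Let $v_0,E_0,B_0\in H^s(\R^3)$ be such that $\norm{v_0}_{L^\infty}<1$, $\div B_0=0$, and $\rho_0:=\div E_0+n$ is a probability density. Then for some $T>0$ System \eqref{macro} has a unique solution with these data such that $\sup|v|<1$ and
\begin{equation*}
(v,F)\in\mathcal C([0,T],H^s)\cap\mathcal C^1([0,T],H^{s-1}).
\end{equation*}
It is a regular solution in the sense of Definition \ref{def_macro}.
\end{theorem}

For $\lambda=0$ results of this kind are known, see for example \cite{Salvi}. A direct energy estimate loses a derivative, because $\rho$ is less regular than $v$. We avoid the loss by eliminating $\rho$ and using $Q_v$ as a symmetrizer.

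We will use the notation
\begin{gather*}
\bA_uF:=(E+u\times B,\;B-u\times E),\qquad \bJ F:=(\curl B,-\curl E),\qquad\bL_u:=\bJ+u\cdot\nabla,\\
\sigma(F):=E\otimes E+B\otimes B-\tfrac12|F|^2I.
\end{gather*}
The matrix $\bA_u$ is symmetric, $Q_u(F)=\frac12F\cdot\bA_uF$, and
\begin{equation}\label{inverse}
\bA_u^{-1}(z,0)=(\Gamma_uz,\;u\times\Gamma_uz)\qquad\text{for }z\in\R^3.
\end{equation}
We have $\bJ=\sum_k\bJ_k\partial_k$ with symmetric matrices $\bJ_k$, so $\bJ$ and $\bL_u$ are formally skew-adjoint. For a constant vector $u$, the formula $\curl(u\times X)=u\div X-(u\cdot\nabla)X$ gives
\begin{equation}\label{JA}
\bJ(\bA_uF)=\bL_uF-(u\div E,\;u\div B).
\end{equation}
We also recall that a solution of Maxwell's equations with charge $\varrho$ and current $j$ satisfies
\begin{equation}\label{conservation}
\partial_t\frac{|F|^2}2+\div(E\times B)=-j\cdot E,\qquad
\partial_t(E\times B)-\div\sigma(F)=-\varrho E-j\times B.
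\end{equation}
By mollification in $x$, these identities hold in the sense of distributions as soon as $F$, $\varrho$ and $j$ belong to $L^\infty([0,T],L^2)$.

\subsection{Properties of the field of a uniformly moving charge}\label{sub_soliton}

We say that a smooth function $U$ on $\R^3$ is a \emph{profile of order $k$} if
\begin{equation*}
|\nabla^mU(y)|\leq C_m(1+|y|)^{-k-m}\qquad\text{for all }m\geq0.
\end{equation*}
Let $k\in\{1,2\}$. A Fourier multiplier that is smooth away from the origin and homogeneous of degree $k-3$ has a kernel that is smooth away from the origin and homogeneous of degree $-k$. It therefore maps $\mathcal C_c^\infty$ into the profiles of order $k$. If the multiplier depends smoothly on parameters, the same holds for its derivatives with respect to them, with locally uniform constants.

\begin{proposition}\label{prop_soliton}
For $|u|<1$ the following properties hold.
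\begin{enumerate}
\item $\psi_u$ and $\sS_u$ are profiles of order $1$ and $2$ respectively. So are their derivatives in $u$, and the bounds are locally uniform in $u$.
\item $\div\sE_u=\phi$, $\div\sB_u=0$, $\bA_u\sS_u=(-\nabla\psi_u,0)$ and $\bL_u\sS_u=(u\phi,0)$.
\item $\displaystyle\int Q_u(\sS_u)=\frac12\int\nabla\psi_u\cdot\Gamma_u\nabla\psi_u=\frac12\int\psi_u\phi=W(u)$.
\item The field momentum $\Pi(u):=\int\sE_u\times\sB_u$ equals $-\nabla W(u)$. In particular $P_\lambda=P_0+\lambda\Pi$, and $\Pi'(u)$ is symmetric.
\item For every $3\times3$ matrix $M$,
\begin{equation*}
\int M:\sigma(\sS_u)+\int\phi(y)\,My\cdot(\sE_u+u\times\sB_u)\dd y+\Pi(u)\cdot Mu=0.
\end{equation*}
\end{enumerate}
\end{proposition}

These facts are classical, and (5) is a form of von Laue's theorem \cite{Laue}. We include the short proof.

\begin{proof}
We have $\widehat{\psi_u}(k)=(1-|u|^2)\widehat\phi(k)/(|k|^2-(u\cdot k)^2)$, which gives (1).

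The first identity in (2) is the definition of $\psi_u$. The second holds because $\sB_u$ is a multiple of $u\times\nabla\psi_u$. The third is \eqref{inverse}. It implies $\bJ(\bA_u\sS_u)=0$, so the fourth follows from \eqref{JA}.

The first two equalities in (3) follow from (2) and an integration by parts. For the last one we use Plancherel's formula, the radial symmetry of $\phi$, and the fact that the mean of $(1-(u\cdot k)^2)^{-1}$ over the sphere $|k|=1$ is $\operatorname{artanh}|u|/|u|$.

To prove (4) we differentiate $W(u)=\int Q_u(\sS_u)$:
\begin{equation*}
\partial_{u_k}W=-\Pi_k(u)-\int\nabla\psi_u\cdot\partial_{u_k}\sE_u.
\end{equation*}
The integral vanishes since $\div\partial_{u_k}\sE_u=0$.

By (2), $\sS_u(x-tu)$ solves Maxwell's equations with charge $\phi(x-tu)$ and current $u\phi(x-tu)$. The second law in \eqref{conservation} then reads
\begin{equation*}
-(u\cdot\nabla)(\sE_u\times\sB_u)-\div\sigma(\sS_u)+\phi\,(\sE_u+u\times\sB_u)=0.
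\end{equation*}
We multiply by $My$ and integrate by parts. There is no contribution from infinity because $|\sS_u|^2\leq C|y|^{-4}$. This gives (5).
\end{proof}

Expanding \eqref{defP} in series we find
\begin{equation}\label{series}
W(u)=e_0\Big(1-\sum_{k\geq1}\frac{2|u|^{2k}}{4k^2-1}\Big).
\end{equation}
Hence $\Pi'=-\nabla^2W$ is positive definite, and so is $P_\lambda'$ for every $\lambda\geq0$.

\subsection{Monokinetic Vlasov--Maxwell system}

\begin{proof}[Proof of Theorem \ref{thm_lwp}]
We replace $\rho$ by $\div E+n$ in the equation for $E$, and we add the term $-v\div B$ to the right-hand side of the equation for $B$. By the matrix identity behind \eqref{JA}, the result is
\begin{equation}\label{symmetric}
\left\{
\begin{aligned}
&\partial_tv+(v\cdot\nabla)v=P_\lambda'(v)^{-1}(E+v\times B),\\
&\bA_v\partial_tF+\sum_{k=1}^3\big(v_k\bA_v-\bA_v\bJ_k\bA_v\big)\partial_kF=-\bA_v(nv,0).
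\end{aligned}\right.
\end{equation}
This is a quasilinear symmetric hyperbolic system for $(v,F)$. Its coefficients are smooth on $\{|v|<1\}$ and its right-hand side vanishes at $(v,F)=0$. Such a system has a unique local solution in $\mathcal C_tH^s\cap\mathcal C^1_tH^{s-1}$ whenever $s>5/2$ and the data belong to $H^s$ and take values in a compact subset of the domain of the coefficients \cite{Kato,Majda}.

Taking divergences, we see that $\rho:=\div E+n$ and $\div B$ solve the continuity equation with the Lipschitz velocity $v$. Thus $\rho(t)$ is a probability density and $\div B=0$, so that \eqref{macro} holds. Conversely every solution of \eqref{macro} solves \eqref{symmetric}, which gives uniqueness. Since $s\geq4$, the bounds of Definition \ref{def_macro} follow from the equations and the embedding $H^2\subset L^\infty$.
\end{proof}

\section{Mean-field limit}\label{sec3}

We write $\widetilde F=(\widetilde E,\widetilde B):=F_N-F=G+\sum_iS_i$, and we denote by $U^E$ and $U^B$ the two components of a function $U$ with values in $\R^6$. We also set
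\begin{equation*}
\rho_i:=\frac1N\phi_r(\cdot-q_i),\qquad w_i:=\frac{p_i}{\sqrt{1+|p_i|^2}},\qquad\xi_i:=w_i-v_i,\qquad\cJ:=\cI+\ell^2.
\end{equation*}
Let $h(p):=\sqrt{1+|p|^2}$ and $z_i:=p_i-P_0(v_i)$. Since $P_0=(\nabla h)^{-1}$, the $i$-th term in the sum defining $\cK$ is $h(p_i)-h(P_0(v_i))-v_i\cdot z_i$. As $\nabla^2h$ is positive definite and $\sup|v|<1$, this term is comparable to $\min(|z_i|^2,|z_i|)$. By Taylor's formula and the bound $|\xi_i|\leq\min(2,|z_i|)$ we obtain
\begin{equation}\label{kinetic}
\frac1N\sum_{i=1}^N\Big(\min(1,|z_i|^2)+|\xi_i|^2+|z_i||\xi_i|+|P_0'(v_i)\xi_i-z_i|\Big)\leq C\cK.
\end{equation}

\subsection{Proof of Proposition \ref{prop_coercive}}

We begin with the estimates that will bound all error terms. Let $\mathbf 1_i$ be the indicator function of $B(q_i,2\ell)$, let $d_i(x):=|x-q_i|+r$, and define
\begin{equation*}
\omega_i:=\frac{\mathbf 1_i}{Nd_i^2},\qquad\kappa_i:=\frac{\mathbf 1_i}{Nd_i},\qquad\eta_i:=\kappa_i+\frac{\mathbf 1_i}{N\ell^2}.
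\end{equation*}
Since $d_i\leq3\ell$ on $B(q_i,2\ell)$, we have $\kappa_i\leq3\ell\,\omega_i$ and $\eta_i\leq C\omega_i$.

Let $\chi_i:=\chi((\cdot-q_i)/\ell)$. For a profile $U$ of order $2$ and a profile $V$ of order $1$ we set
\begin{equation*}
[U]_i:=\frac{\chi_i}{Nr^2}\,U\Big(\frac{\cdot-q_i}r\Big),\qquad
\langle V\rangle_i:=\frac{\chi_i}{Nr}\,V\Big(\frac{\cdot-q_i}r\Big).
\end{equation*}
In particular $S_i=[\sS_{v_i}]_i$. Directly from the definitions,
\begin{equation}\label{profiles}
|[U]_i|\leq C\omega_i,\qquad|\langle V\rangle_i|\leq C\kappa_i,\qquad\nabla\langle V\rangle_i=[\nabla V]_i+O(\eta_i).
\end{equation}
If $U_1$ and $U_2$ have order $2$, removing the cutoff changes $\int[U_1]_i\cdot[U_2]_i$ by $O(N^{-2}\ell^{-1})$. As $N^{-1}\leq\ell^3$, this gives
\begin{equation}\label{self}
\int[U_1]_i\cdot[U_2]_i=\frac{\lambda_N}N\int U_1\cdot U_2+O\Big(\frac{\ell^2}N\Big).
\end{equation}

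\begin{lemma}\label{lemma_errors}
The following bounds hold.
\begin{enumerate}
\item For each $i$, $\displaystyle\int\big(\eta_i\omega_i+\ell^{-2}\kappa_i^2+\kappa_i\big)\leq\frac{C\ell^2}N$ and $\displaystyle\int\omega_i^2\leq\frac CN$.
\item $\displaystyle\sum_{i\neq j}\int(\omega_i\omega_j+\kappa_i\rho_j)\leq C\cI$.
\item $\displaystyle\Big\lVert\sum_i\eta_i\Big\rVert_{L^2}^2+\ell^{-2}\Big\lVert\sum_i\kappa_i\Big\rVert_{L^2}^2\leq C\cJ$.
\item $\displaystyle\sum_i\int\big(\eta_i|\widetilde F|+\eta_i|G|+|\xi_i|\,\omega_i|G|\big)\leq C\cN$.
\item If $\alpha_i,\beta_i$ are $\mathcal C^1$ functions with $|\alpha_i|+|\beta_i|\leq C\kappa_i$, then
\begin{equation*}
\sum_i\bigg|\int G\cdot(\nabla\alpha_i,\nabla\beta_i)\bigg|\leq C\cJ.
\end{equation*}
\end{enumerate}
\end{lemma}

\begin{proof}
In polar coordinates we find
\begin{equation*}
\int\eta_i\omega_i\leq\frac C{N^2}\Big(\ln\frac{3\ell}r+\frac1\ell\Big),\qquad
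\int\kappa_i^2\leq\frac{C\ell}{N^2},\qquad\int\kappa_i\leq\frac{C\ell^2}N,\qquad\int\omega_i^2\leq\frac C{N^2r}.
\end{equation*}
This proves (1), because $1/r\leq CN$ and $\ell\geq N^{-1/3}$.

The integrals in (2) vanish unless $|q_i-q_j|\leq4\ell$. The quantity $\int_{\R^3}d_i^{-2}d_j^{-2}$ is bounded by $C/|q_i-q_j|$ and also by $C/r$. Moreover $d_i\geq\max(r,|q_i-q_j|)$ on the support of $\rho_j$. This proves (2).

To get (3) we expand the squares. We use (1) for the diagonal terms, and (2) together with $\eta_i+\ell^{-1}\kappa_i\leq C\omega_i$ for the others. The same expansion, with \eqref{kinetic} and $|\xi_i|\leq2$, gives
\begin{equation*}
\Big\lVert\sum_i|\xi_i|\,\omega_i\Big\rVert_{L^2}^2\leq C(\cK+\cI),\qquad\sum_{i,j}\int\eta_i\omega_j\leq C\cJ.
\end{equation*}
Since $|\widetilde F|\leq|G|+C\sum_j\omega_j$, (4) follows from the Cauchy--Schwarz inequality.

Finally $\chi_j=1$ on the support of $\rho_j$, so that $\div S_j^E=\rho_j+O(\eta_j/\ell)$ and $\div S_j^B=O(\eta_j/\ell)$. As $\div\widetilde E=\rho_N-\rho$ and $\div\widetilde B=0$, we get
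\begin{equation*}
|\div G^E|+|\div G^B|\leq\rho+\frac C\ell\sum_j\eta_j.
\end{equation*}
After an integration by parts, the sum in (5) is therefore at most $C\sum_i\int\kappa_i+C\sum_{i,j}\int\omega_i\eta_j\leq C\cJ$.
\end{proof}

Let $\cH^0:=\cH-C_0\ell^2$. We first show that the energy controls close pairs.

\begin{claim}\label{claim_pairs}
We have $\cH^0\geq\cK+c\,\cI-C\ell^2$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim_pairs}]
By \eqref{inverse} and convexity, $Q_u(\widetilde F)\geq-z\cdot\widetilde E-\frac12z\cdot\Gamma_uz$ for every $z\in\R^3$. We take $u=v(x)$ and $z=\nabla\psi(x)$ with $\psi\in H^1$, and we integrate. Using Gauss's law and $\psi\rho\leq\frac12\ell^{-2}\psi^2+\frac12\ell^2\rho^2$, we obtain
\begin{equation*}
\int Q_v(\widetilde F)\geq\int\psi\rho_N-\mathcal D(\psi)-C\ell^2,\qquad
\mathcal D(\psi):=\frac12\int\big(\nabla\psi\cdot\Gamma_{v(x)}\nabla\psi+\ell^{-2}\psi^2\big).
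\end{equation*}
Let $g(x,y)$ be the Green function of $-\div(\Gamma_{v(x)}\nabla)+\ell^{-2}$. Maximizing over $\psi$ gives
\begin{equation}\label{green}
\int Q_v(\widetilde F)\geq\frac12\sum_{i,j}\iint g(x,y)\rho_i(x)\rho_j(y)\dd x\dd y-C\ell^2.
\end{equation}

By Aronson's theorem \cite{Aronson}, the heat kernel at time $\tau$ of the uniformly elliptic operator $\div(\Gamma_{v(x)}\nabla)$ is at least $c\,\tau^{-3/2}e^{-C|x-y|^2/\tau}$, with constants that depend only on the ellipticity bounds. Integrating against $e^{-\tau/\ell^2}\dd\tau$, we see that $g\geq0$, and that $g(x,y)\geq c/|x-y|$ when $|x-y|\leq6\ell$. On the support of $\rho_i\otimes\rho_j$ we have $|x-y|\leq|q_i-q_j|+2r$. Hence the terms $i\neq j$ in \eqref{green} add up to at least $c\,\cI$.

For the diagonal terms we use the test function $\Psi_i:=\langle\psi_{v_i}\rangle_i$:
\begin{equation*}
\frac12\iint g\,\rho_i\otimes\rho_i\geq\int\Psi_i\rho_i-\mathcal D(\Psi_i).
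\end{equation*}
By Proposition \ref{prop_soliton}(3), $\int\Psi_i\rho_i=2\lambda_NW(v_i)/N$. Since $|\Gamma_{v(x)}-\Gamma_{v_i}|\leq Cd_i$, the same proposition together with \eqref{profiles}, \eqref{self} and Lemma \ref{lemma_errors}(1) gives $\mathcal D(\Psi_i)=\lambda_NW(v_i)/N+O(\ell^2/N)$. The diagonal terms thus add up to at least $\frac{\lambda_N}N\sum_iW(v_i)-C\ell^2$, and the claim follows.
\end{proof}

We now expand the field energy:
\begin{equation*}
\int Q_v(\widetilde F)=\int Q_v(G)+\sum_i\int Q_v(S_i)+\sum_i\int G\cdot\bA_vS_i+O(\cI).
\end{equation*}
We have $|(\bA_{v(x)}-\bA_{v_i})S_i|\leq C\kappa_i$. By \eqref{self} and Lemma \ref{lemma_errors}(1), the first sum is $\frac{\lambda_N}N\sum_iW(v_i)+O(\ell^2)$. By Proposition \ref{prop_soliton}(2) and \eqref{profiles}, $\bA_vS_i=(-\nabla\Psi_i,0)+O(\eta_i)$. Points (3) and (5) of Lemma \ref{lemma_errors} then bound the second sum, and we find
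\begin{equation}\label{expansion}
\bigg|\cH^0-\cK-\int Q_v(G)\bigg|\leq C\cJ+C\cJ^{1/2}\norm G_{L^2}.
\end{equation}
This gives $\cH\leq C\cN$. For $C_0$ large, Claim \ref{claim_pairs} gives $\cK+\cJ\leq C\cH$. By \eqref{expansion} and Young's inequality we then have $\norm G_{L^2}^2\leq C(\cH+\cJ)\leq C\cH$. Proposition \ref{prop_coercive} is proved.

\subsection{Proof of Theorem \ref{thm_main}}

All the quantities above now depend on time, and $\dot q_i=w_i$. Consider a triple $\theta=(u,a,M)$ made of a velocity $|u|<1$, a vector $a$ and a matrix $M$. We define a quadratic form $b_\theta$ on $\R^6$, with symmetric matrix $\bB_\theta$, by
\begin{equation*}
b_\theta(U)=\tfrac12U\cdot\bB_\theta U:=M:\sigma(U)-(a-Mu)\cdot(U^E\times U^B).
\end{equation*}
We set
\begin{equation*}
\theta(t,x):=\big(v,\;\partial_tv+(v\cdot\nabla)v,\;\nabla v\big)(t,x),\qquad\theta_i=(v_i,a_i,M_i):=\theta(t,q_i(t)),
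\end{equation*}
with the convention $(\nabla v)y=(y\cdot\nabla)v$. The map $\theta(t,x)$ is Lipschitz and of class $\mathcal C^1$, and its values stay in a compact set of triples. Note that $\frac{\mathrm d}{\mathrm dt}v_i=a_i+M_i\xi_i$.

\begin{claim}\label{claim_derivative}
The function $\cH_N$ is Lipschitz, and for almost every time $\frac{\mathrm d}{\mathrm dt}\cH_N=T_1+T_2+T_3$, where
\begin{align*}
T_1&:=\int b_{\theta(t,x)}(\widetilde F)\dd x,\\
T_2&:=\sum_i\int\rho_i\,(v-v_i)\cdot(\widetilde E+w_i\times\widetilde B)\dd x,\\
T_3&:=\frac1N\sum_i\Big(\xi_i\cdot\big(\phi_r\ast(E+w_i\times B)\big)(q_i)-\big(p_i-P_{\lambda_N}(v_i)\big)\cdot(a_i+M_i\xi_i)\Big).
\end{align*}
\end{claim}

\begin{proof}[Proof of Claim \ref{claim_derivative}]
The field $\widetilde F$ solves Maxwell's equations with charge $\varrho=\rho_N-\rho$ and current $j=j_N-\rho v$. We integrate the first law in \eqref{conservation} and test the second one against $-v$. This gives
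\begin{equation*}
\frac{\mathrm d}{\mathrm dt}\int Q_v(\widetilde F)=T_1+\int\Big(v\cdot(\varrho\widetilde E+j\times\widetilde B)-j\cdot\widetilde E\Big).
\end{equation*}
The pair $(\rho,\rho v)$ does not contribute to the last integral, which is therefore equal to
\begin{equation*}
\sum_i\int\rho_i\,(v-w_i)\cdot(\widetilde E+w_i\times\widetilde B).
\end{equation*}
The gradient of $u\mapsto-\sqrt{1-|u|^2}-\lambda_NW(u)$ is $P_{\lambda_N}$. So the derivative of the remaining terms of \eqref{defH} is
\begin{equation*}
\frac1N\sum_i\Big(\xi_i\cdot\dot p_i-\big(p_i-P_{\lambda_N}(v_i)\big)\cdot(a_i+M_i\xi_i)\Big).
\end{equation*}
We insert $\frac1N\dot p_i=\int\rho_i(\widetilde E+w_i\times\widetilde B)+\int\rho_i(E+w_i\times B)$ and add the two expressions.
\end{proof}

We next isolate the part of this derivative that is not bounded by the energy. For $\theta=(u,a,M)$ define the profile of order $2$
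\begin{equation*}
Z_\theta(y):=\bB_\theta\sS_u(y)+\phi(y)\,(My,\;My\times u).
\end{equation*}
Let $\sS_i'$ be the derivative of $u\mapsto\sS_u$ at $v_i$ in the direction $\xi_i$, and set
\begin{equation}\label{defR}
\mathcal R:=\sum_i\Big(\int G\cdot[Z_{\theta_i}]_i-\frac{\lambda_N}N\int Z_{\theta_i}\cdot\sS_i'\Big).
\end{equation}

\begin{claim}\label{claim_linear}
For almost every time, $\frac{\mathrm d}{\mathrm dt}\cH_N=\mathcal R+O(\cN+|\lambda_N-\lambda|^2)$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim_linear}]
In $T_1$ we insert $\widetilde F=G+\sum_iS_i$. The term quadratic in $G$ is $O(\cN)$, and the products of $S_i$ and $S_j$ with $i\neq j$ add up to $O(\cI)$. In the other terms we replace $\theta(t,x)$ by $\theta_i$. The error is controlled by Lemma \ref{lemma_errors}, because $|(\bB_{\theta(t,x)}-\bB_{\theta_i})S_i|\leq C\kappa_i$. With \eqref{self} we get
\begin{equation}\label{T1}
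T_1=\sum_i\Big(\int G\cdot[\bB_{\theta_i}\sS_{v_i}]_i+\frac{\lambda_N}N\int b_{\theta_i}(\sS_{v_i})\Big)+O(\cN).
\end{equation}

For $T_2$, Taylor's formula and the bound $r^2\rho_i\leq C\kappa_i$ give
\begin{equation*}
\rho_i\,(v-v_i)=[\phi\,M_iy]_i+O(\kappa_i).
\end{equation*}
By Lemma \ref{lemma_errors}(4) the remainder contributes $O(\cN)$. In the main term we split $\widetilde F$ again. The fields $S_j$ with $j\neq i$ contribute $O(\cI)$. In the part containing $G$ we replace $w_i$ by $v_i$, at the cost of $C\sum_i|\xi_i|\int\omega_i|G|\leq C\cN$. Hence
\begin{equation}\label{T2}
\begin{aligned}
T_2={}&\sum_i\int G\cdot\big[\phi\,(M_iy,M_iy\times v_i)\big]_i\\
&+\frac{\lambda_N}N\sum_i\int\phi\,M_iy\cdot(\sE_{v_i}+w_i\times\sB_{v_i})\dd y+O(\cN).
\end{aligned}
\end{equation}

For $T_3$ we use the Lipschitz bound on $F$, the identity $\xi_i\cdot(\xi_i\times B)=0$ and the momentum equation in \eqref{macro}:
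\begin{equation*}
\xi_i\cdot\big(\phi_r\ast(E+w_i\times B)\big)(q_i)=\xi_i\cdot\big(P_0'(v_i)+\lambda\Pi'(v_i)\big)a_i+O(r|\xi_i|).
\end{equation*}
Moreover $p_i-P_{\lambda_N}(v_i)=z_i-\lambda_N\Pi(v_i)$. Since $P_0'$ is symmetric, the terms without $\Pi$ are
\begin{equation*}
a_i\cdot\big(P_0'(v_i)\xi_i-z_i\big)-z_i\cdot M_i\xi_i+O(r|\xi_i|),
\end{equation*}
and their average is $O(\cK+r^2)$ by \eqref{kinetic}. Replacing $\lambda$ by $\lambda_N$ costs $O(\cK+|\lambda_N-\lambda|^2)$. As $\Pi'$ is also symmetric,
\begin{equation}\label{T3}
T_3=\frac{\lambda_N}N\sum_i\Big(a_i\cdot\Pi'(v_i)\xi_i+\Pi(v_i)\cdot(a_i+M_i\xi_i)\Big)+O(\cN+|\lambda_N-\lambda|^2).
\end{equation}

The terms containing $G$ in \eqref{T1} and \eqref{T2} give the first part of $\mathcal R$. To identify the others, fix $\theta=(u,a,M)$. For every $|w|<1$, Proposition \ref{prop_soliton}(5) can be written as
\begin{equation*}
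\int b_\theta(\sS_w)+\int\phi\,My\cdot(\sE_w+w\times\sB_w)\dd y+\Pi(w)\cdot\big(a+M(w-u)\big)=0.
\end{equation*}
We add the value of this identity at $w=u$ and its derivative at $w=u$ in a direction $\xi$. Writing $\sS'$ for the corresponding derivative of $\sS_w$, we obtain
\begin{multline*}
\int b_\theta(\sS_u)+\int\phi\,My\cdot\big(\sE_u+(u+\xi)\times\sB_u\big)\dd y+a\cdot\Pi'(u)\xi+\Pi(u)\cdot(a+M\xi)\\
=-\int Z_\theta\cdot\sS'.
\end{multline*}
With $\theta=\theta_i$ and $\xi=\xi_i$, this shows that the remaining terms of \eqref{T1}, \eqref{T2} and \eqref{T3} give the second part of $\mathcal R$.
\end{proof}

The quantity $\mathcal R$ is linear in $G$ and in the $\xi_i$. To remove it we solve a stationary Maxwell equation in the frame of each particle.

\begin{lemma}\label{lemma_corrector}
For each $\theta=(u,a,M)$ there are profiles $\Phi_\theta$, $\alpha_\theta$ and $\beta_\theta$ of order $1$, with values in $\R^6$, $\R$ and $\R$ respectively, such that
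\begin{equation}\label{cell}
\bL_u\Phi_\theta=Z_\theta-(\nabla\alpha_\theta,\nabla\beta_\theta).
\end{equation}
They are smooth in $\theta$, their derivatives in $\theta$ have order $1$, and all bounds are locally uniform in $\theta$. Moreover, if $\xi\in\R^3$ and $\sS'$ is the derivative of $\sS_u$ in the direction $\xi$, then
\begin{equation}\label{cell_identity}
\int(\bL_{u+\xi}\Phi_\theta)\cdot\sS_u+\int\phi\,(u+\xi)\cdot\Phi_\theta^E=-\int Z_\theta\cdot\sS'.
\end{equation}
\end{lemma}

\begin{proof}
Let $\alpha_\theta:=\Delta^{-1}\div Z_\theta^E$ and $\beta_\theta:=\Delta^{-1}\div Z_\theta^B$. Both components of $Z_\theta^0:=Z_\theta-(\nabla\alpha_\theta,\nabla\beta_\theta)$ are divergence free. On such fields $\bJ^2=\Delta$, so that $\bL_u\bL_{-u}=\Delta-(u\cdot\nabla)^2$. This operator is elliptic because $|u|<1$. Hence
\begin{equation*}
\Phi_\theta:=\bL_{-u}\big(\Delta-(u\cdot\nabla)^2\big)^{-1}Z_\theta^0
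\end{equation*}
solves \eqref{cell}, the composite operator being understood as one Fourier multiplier.

The three functions are obtained from $Z_\theta$ by multipliers of degree $-1$. They are therefore sums of multipliers of degree $-2$ applied to $\phi$ and of multipliers of degree $-1$ applied to the functions $y_k\phi$. All these multipliers are smooth away from the origin and smooth in $\theta$. The bounds follow from the observation made before Proposition \ref{prop_soliton}.

Differentiating $\bL_u\sS_u=(u\phi,0)$ in $u$ gives $\bL_u\sS'=(\xi\phi,0)-(\xi\cdot\nabla)\sS_u$. Therefore
\begin{equation*}
\big((u+\xi)\phi,0\big)-\bL_{u+\xi}\sS_u=\bL_u\sS'.
\end{equation*}
We may integrate by parts a product of profiles of order $1$ and $2$, since it is $O(|y|^{-3})$. The left-hand side of \eqref{cell_identity} is thus equal to
\begin{equation*}
\int\Phi_\theta\cdot\bL_u\sS'=-\int(\bL_u\Phi_\theta)\cdot\sS'=-\int Z_\theta\cdot\sS'.
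\end{equation*}
In the last step we used \eqref{cell} and the fact that both components of $\sS'$ are divergence free.
\end{proof}

We define the corrector by
\begin{equation*}
\mathcal C_N(t):=\sum_i\int\Phi_i\cdot\widetilde F\dd x,\qquad\Phi_i:=\langle\Phi_{\theta_i}\rangle_i.
\end{equation*}

\begin{claim}\label{claim_corrector}
The function $\mathcal C_N$ is Lipschitz. It satisfies $|\mathcal C_N|\leq C\ell\,\cN+C\ell^2$ and, for almost every time,
\begin{equation*}
\frac{\mathrm d}{\mathrm dt}\mathcal C_N=-\mathcal R+O(\cN).
\end{equation*}
\end{claim}

\begin{proof}[Proof of Claim \ref{claim_corrector}]
By \eqref{profiles}, the bound $\kappa_i\leq3\ell\,\omega_i$ and Lemma \ref{lemma_errors},
\begin{equation*}
|\mathcal C_N|\leq C\sum_i\int\kappa_i\Big(|G|+\omega_i+\sum_{j\neq i}\omega_j\Big)\leq C\ell\,\cJ^{1/2}\norm G_{L^2}+C\ell^2+C\ell\,\cI.
\end{equation*}
This is the first estimate.

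The function $\Phi_i$ is $\mathcal C^1$ and compactly supported, and it depends on time only through $x-q_i$ and $\theta_i$. Since $|\dot\theta_i|\leq C$, we have $\partial_t\Phi_i=-(w_i\cdot\nabla)\Phi_i+O(\kappa_i)$. We test the equation $\partial_t\widetilde F=\bJ\widetilde F-(j_N-\rho v,0)$ against $\Phi_i$ and use \eqref{profiles}:
\begin{equation*}
\frac{\mathrm d}{\mathrm dt}\int\Phi_i\cdot\widetilde F=-\int[\bL_{w_i}\Phi_{\theta_i}]_i\cdot\widetilde F-\int\Phi_i^E\cdot(j_N-\rho v)+O\Big(\int\eta_i|\widetilde F|\Big).
\end{equation*}
We sum over $i$, with $\widetilde F=G+\sum_jS_j$ and $j_N=\sum_jw_j\rho_j$. By Lemma \ref{lemma_errors}, the remainders, the terms containing $\rho v$ and the terms with $j\neq i$ add up to $O(\cN)$. Two groups of terms are left.

By \eqref{self} and \eqref{cell_identity}, the terms with $j=i$ give, for each $i$,
\begin{multline*}
-\frac{\lambda_N}N\Big(\int(\bL_{w_i}\Phi_{\theta_i})\cdot\sS_{v_i}+\int\phi\,w_i\cdot\Phi_{\theta_i}^E\Big)+O\Big(\frac{\ell^2}N\Big)\\
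=\frac{\lambda_N}N\int Z_{\theta_i}\cdot\sS_i'+O\Big(\frac{\ell^2}N\Big).
\end{multline*}
For the terms containing $G$ we write $\bL_{w_i}=\bL_{v_i}+\xi_i\cdot\nabla$. By \eqref{cell} and \eqref{profiles},
\begin{equation*}
[\bL_{w_i}\Phi_{\theta_i}]_i=[Z_{\theta_i}]_i-\big(\nabla\langle\alpha_{\theta_i}\rangle_i,\nabla\langle\beta_{\theta_i}\rangle_i\big)+O(\eta_i+|\xi_i|\,\omega_i).
\end{equation*}
Points (4) and (5) of Lemma \ref{lemma_errors} show that these terms add up to $-\sum_i\int G\cdot[Z_{\theta_i}]_i+O(\cN)$. Comparing with \eqref{defR} concludes the proof.
\end{proof}

Claims \ref{claim_linear} and \ref{claim_corrector}, together with Proposition \ref{prop_coercive}, give
\begin{equation*}
\frac{\mathrm d}{\mathrm dt}(\cH_N+\mathcal C_N)\leq C\big(\cH_N+|\lambda_N-\lambda|^2\big).
\end{equation*}
Since $\ell\to0$, we also have $|\mathcal C_N|\leq\frac12\cH_N+C\ell^2$ for $N\geq N_0$. Integrating in time,
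\begin{equation*}
\cH_N(t)\leq3\cH_N(0)+C\big(\ell^2+|\lambda_N-\lambda|^2\big)+C\int_0^t\cH_N(s)\dd s.
\end{equation*}
Estimate \eqref{main_estimate} follows from Gr\"onwall's lemma.

\subsection{Proof of Proposition \ref{prop_convergence}}

We have $\norm{\sum_iS_i}_{L^1}\leq C\sum_i\int\omega_i\leq C\ell$. By Proposition \ref{prop_coercive},
\begin{equation*}
\norm{\widetilde F}_{L^1+L^2}\leq\norm G_{L^2}+C\ell\leq C\cH^{1/2}.
\end{equation*}

Let $\bar\zeta(x):=\zeta(x,P_0(v(x)))$, which is Lipschitz and compactly supported. Replacing $\zeta(q_i,p_i)$ by $\bar\zeta(q_i)$ in \eqref{conv_empirical} costs $\frac{C_\zeta}N\sum_i\min(1,|z_i|)$, and this is at most $C_\zeta\cK^{1/2}$ by \eqref{kinetic}. Next, by Gauss's law,
\begin{equation*}
\frac1N\sum_i\bar\zeta(q_i)-\int\bar\zeta\rho=\int\bar\zeta\,(\rho_N-\rho)+O(C_\zeta r)=-\int\nabla\bar\zeta\cdot\widetilde E+O(C_\zeta r).
\end{equation*}
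As $\nabla\bar\zeta\in L^2\cap L^\infty$, this proves \eqref{conv_empirical}.

Assume now that $\cH\to0$. By \eqref{self} and Lemma \ref{lemma_errors}(2),
\begin{equation*}
\Big\lVert\sum_iS_i\Big\rVert_{L^2}^2=\frac{\lambda_N}N\sum_i\norm{\sS_{v_i}}_{L^2}^2+O(\cJ).
\end{equation*}
The limit in \eqref{conv_empirical} is a probability measure, so the convergence extends to bounded continuous test functions. The right-hand side above therefore tends to that of \eqref{defect}. Since $\norm G_{L^2}\to0$, we obtain \eqref{defect}. In particular $\widetilde F$ is bounded in $L^2$. As it tends to zero in $L^1+L^2$, it tends to zero weakly in $L^2$.

\subsection{Proof of Proposition \ref{prop_data}}

We have $\div Y_i^E=\rho_i$, $\div Y_i^B=0$ and $N\,\mathbb E\rho_i=\phi_r\ast\rho_0$, so the constraints hold. By Proposition \ref{prop_coercive} it is enough to bound $\mathbb E\,\cN$. Clearly $\cK=0$, and
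\begin{equation*}
\mathbb E\,\cI\leq\norm{\rho_0}_{L^\infty}\int_{|x|\leq4\ell}\frac{\dd x}{|x|}\leq C\ell^2.
\end{equation*}
With $X_i:=Y_i-S_i$ we can write
\begin{equation*}
G=\sum_i(X_i-\mathbb EX_i)-N\,\mathbb ES_1+\big(\nabla\Delta^{-1}(\phi_r\ast\rho_0-\rho_0),0\big)=:G_1+G_2+G_3.
\end{equation*}
The $X_i$ are independent and $\norm{X_i}_{L^2}^2\leq C/(N^2\ell)$. Hence $\mathbb E\norm{G_1}_{L^2}^2\leq C/(N\ell)\leq C\ell^2$.

Next, $|G_2|\leq C\rho_0\ast(|x|^{-2}\mathbf 1_{|x|\leq2\ell})$, so Young's inequality gives $\norm{G_2}_{L^2}\leq C\ell\norm{\rho_0}_{L^2}$.

Finally $|\widehat\phi(rk)-\widehat\phi(0)|\leq Cr|k|$, so Plancherel's formula gives $\norm{G_3}_{L^2}\leq Cr\norm{\rho_0}_{L^2}$. Altogether $\mathbb E\,\cN\leq C\ell^2$, which proves Proposition \ref{prop_data}.

\end{document}
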